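\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\mult}{mult}
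\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}

\keywords{Artin-Mazur zeta function, P\'olya-Carlson dichotomy, H\'enon map, parabolic periodic point}
\subjclass[2020]{Primary: 37P35, 37F80. Secondary: 37C30, 14G40.}

\begin{document}
\title[The P\'olya-Carlson dichotomy in the plane]{The P\'olya-Carlson dichotomy for polynomial automorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a complex H\'enon map of degree $d$. Counted with multiplicity, $f^n$ has $d^n$ fixed points. We prove that at most $e^{o(n)}$ of them are parabolic and that each has multiplicity at most $e^{o(n)}$. Hence the number of distinct fixed points is $d^n$ up to a subexponential error. No hyperbolicity, dissipativity, or genericity is assumed. As the main application, the Artin-Mazur zeta function of every polynomial automorphism of $\C^2$ for which it is defined satisfies the P\'olya-Carlson dichotomy: it is meromorphic in the unit disk, and it is either rational or has the unit circle as a natural boundary. Further applications include a prime orbit theorem with subexponential error and the dichotomy for products of H\'enon maps.
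\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We begin with the problem on zeta functions that motivates this paper and with its solution (Question~\ref{q:plane} and Theorem~\ref{thm:dichotomy}). The main result, an estimate for degenerate periodic points, is stated in Section~\ref{sec:main} once the notation is in place. Both theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:further} contains three more consequences.

Let $f$ be a self-map of a set such that the number $N_n(f)$ of fixed points of the iterate $f^n$ is finite for all $n\geq1$. Its Artin-Mazur zeta function \cite{AM65} is
$$\zeta_f(X)=\exp\left(\sum_{n=1}^{\infty}\frac{N_n(f)}{n}X^n\right)=\prod_{\text{cycles }O}\frac{1}{1-X^{|O|}}\in\Z[[X]].$$
The problem of deciding when this series is rational, algebraic, or transcendental is as old as its definition. For algebraic maps the difficulty is that $N_n(f)$ ignores multiplicities, so it is not computed by intersection theory.

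Bell, Miles, and Ward \cite{BMW14} proposed that, for automorphisms of compact groups, the answer should follow the P\'olya-Carlson theorem \cite{Car21}. That theorem says that a series in $\Z[[X]]$ converging in the unit disk is rational or has the unit circle as a natural boundary. Byszewski and Cornelissen \cite{BC18} raised the corresponding question for endomorphisms of abelian varieties in positive characteristic. Baril Boudreau, Holmes, and Nguyen \cite{BHN23} answered it and also treated a large class of solenoids. In all these works a group structure supplies a closed formula for $N_n(f)$, and the dichotomy is extracted from that formula.

Without a group structure there is no such formula. For a complex rational map of $\bP^1$ of degree at least two, Hinkkanen \cite{Hin94} proved that $\zeta_f$ is rational. The reason is Fatou's theorem that each parabolic cycle attracts one of finitely many critical points. This argument is not available for the basic systems in dimension two, which have no critical points.

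\begin{question}\label{q:plane}
Let $f$ be a polynomial automorphism of $\C^2$ such that every $N_n(f)$ is finite. Must $\zeta_f$ be rational or have a natural boundary?
\end{question}

Friedland and Milnor \cite{FM89} showed that $f$ is conjugate either to a triangular map, for which the question is easy, or to a H\'enon map of some degree $d\geq 2$. In the second case $f^n$ has $d^n$ fixed points counted with multiplicity. Bedford, Lyubich, and Smillie \cite{BLS93} proved that saddle periodic points equidistribute and that $N_n(f)=d^n+o(d^n)$. Their theorem was recently made quantitative by de Th\'elin, Dinh, and Kaufmann \cite{DDK26}. However, an estimate $N_n(f)=d^n+O(\rho^n)$ with $\rho>1$ continues $\zeta_f$ only to the disk of radius $1/\rho$, and the P\'olya-Carlson theorem says nothing about that disk. We prove this estimate for \emph{every} $\rho>1$ and deduce the following.

\begin{theorem}\label{thm:dichotomy}
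The answer to Question~\ref{q:plane} is yes. More precisely, $\zeta_f$ extends meromorphically to the unit disk, and it is either rational or has the unit circle as a natural boundary. It is rational if and only if $f$ has only finitely many cycles with a root of unity among their multipliers.
\end{theorem}

In particular $\zeta_f$ is rational as soon as it is algebraic or D-finite. We do not know whether a H\'enon map can have infinitely many such cycles, so we leave open whether the second alternative occurs.

Let us describe the method and its sources. After specialization, $f$ is defined over a number field. Being parabolic and having a given multiplicity are Galois invariant properties, so we may examine all the conjugates of a periodic point at once.

Every conjugate of a parabolic cycle passes through the set $\cB$ of points carrying a tangent vector that is never expanded, in the future or in the past. We show that, off a curve of controlled degree, very few conjugates of a periodic point lie in $\cB$. This uses the variational idea of Szpiro-Ullmo-Zhang \cite{SUZ97} and Yuan's arithmetic Siu inequality \cite{Yua08}. Related equidistribution theorems are due to Lee \cite{Lee13} for H\'enon maps and, in quantitative form, to Yap \cite{Yap24} for polarized endomorphisms. Here the test function is built from $Df^N$ and $Df^{-N}$. As is customary in transcendence proofs, the auxiliary polynomial is allowed to vanish and is controlled by a zero estimate.

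A counting argument then leaves finitely many curves. They are handled by the dynamical Manin-Mumford theorem of Gauthier-Zhang \cite{GZ26}, conjectured by Dujardin-Favre \cite{DF17}, together with a subharmonicity argument in the spirit of Herman \cite{Her83}. For the multiplicities, we use auxiliary polynomials to build a plurisubharmonic function that peaks along a suitable conjugate of the cycle, and we conclude with Yomdin's local volume estimate \cite{Yom87}.

\section{Degenerate periodic points of H\'enon maps}\label{sec:main}

We write $\N$ for the set of positive integers and regard $\Qbar$ as a subfield of $\C$. The Hermitian norm of a complex vector or matrix is denoted by $\|\cdot\|$, and $dd^c\log|t|$ is the Dirac mass at $0$. The absolute logarithmic Weil height on projective space is denoted by $h$. For a place $v$ of a number field $K$, let $|\cdot|_v$ be the absolute value on $\bar K_v$ extending the usual or a $p$-adic absolute value of $\Q$. We put $|(x,y)|_v=\max\{|x|_v,|y|_v\}$. Curves are reduced algebraic curves in $\C^2$, possibly reducible or empty.

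\begin{definition}\label{def:henon}
A H\'enon map over a field $K\subseteq\C$ is a composition $f=f_s\circ\cdots\circ f_1$ with $s\geq1$, where
$$f_i(x,y)=(y,\,p_i(y)-a_ix),\qquad a_i\in K^*,\quad p_i\in K[y],\quad d_i:=\deg p_i\geq2.$$
Its degree is $d=d_1\cdots d_s$.
\end{definition}

Extend $a_i,p_i,d_i$ to all $i\in\Z$ with period $s$. Define $t_i\in K[x,y]$ by $t_0=x$, $t_1=y$, and
\begin{equation}\label{eq:rec}
p_i(t_i)=t_{i+1}+a_it_{i-1}\qquad(i\in\Z).
\end{equation}
For $n\in\Z$ we have $f^n=(x_n,y_n)$ with $x_n=t_{sn}$ and $y_n=t_{sn+1}$, and this map has degree $d^{|n|}$.

We recall the standard properties of the Green functions $G^{\pm}=\lim d^{-n}\log^+\|f^{\pm n}\|$; see \cite{BS91} and \cite[\S1]{DF17}.
\begin{itemize}
\item[(G1)] They are continuous, non-negative, and plurisubharmonic on $\C^2$. They satisfy $G^\pm\circ f=d^{\pm1}G^\pm$ and $\max\{G^+,G^-\}=\log^+\|z\|+O(1)$. The set $\cK=\{G^+=G^-=0\}$ of points with bounded orbit is compact.
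\item[(G2)] On $\{G^+>0\}$, the function $G^+$ is pluriharmonic and is the locally uniform limit of $d^{-n}\log|y_n|$. For large $R$, every forward orbit in this set eventually stays in the region $|y|>\max\{|x|,R\}$. In that region $G^+-\log|y|$ is bounded, so it extends to a pluriharmonic function of $(x/y,1/y)$ near $(0,0)$.
\end{itemize}

\begin{definition}
Let $z$ be a fixed point of $f^n$. Its multiplicity $\mult_n(z)$ is the local degree of $f^n-\id$ at $z$. We call $z$ parabolic if at least one eigenvalue of $Df^n(z)$ is a root of unity. The defect of $f^n$ is
$$E_n(f)=d^n-N_n(f)=\sum_{f^n(z)=z}(\mult_n(z)-1).$$
\end{definition}

Thus semi-parabolic points count as parabolic. We have $\mult_n(z)>1$ exactly when $1$ is an eigenvalue of $Df^n(z)$, so only parabolic points contribute to the defect.

\begin{example}\label{eg:reversible}
The only fixed point of $f(x,y)=(y,y^2+2y-x)$ is the origin, and $E_1(f)=1$. The involution $(x,y)\mapsto(y,x)$ conjugates $f$ to $f^{-1}$. Its fixed line contains infinitely many periodic points of $f$ \cite[Proposition~7.1]{DF17}. Such lines need separate treatment in the proof.
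\end{example}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $f$ be a H\'enon map over $\C$ and let $\epsilon>0$. For all sufficiently large $n$:
\begin{itemize}
\item[(i)] at most $e^{\epsilon n}$ fixed points of $f^n$ are parabolic;
\item[(ii)] every fixed point $z$ of $f^n$ satisfies $\mult_n(z)\leq e^{\epsilon n}$.
\end{itemize}
Consequently $N_n(f)=d^n+O(e^{\epsilon n})$ for every $\epsilon>0$.
\end{theorem}

\begin{remark}\label{rem:SS}
Shub and Sullivan \cite{SS74} proved that if a point is an isolated fixed point of every iterate of a $C^1$ map, then its fixed point indices under these iterates are bounded. Hence $\mult_n(z)$ is bounded in $n$ for each individual periodic point $z$. The content of (ii) is the uniformity in $z$.
\end{remark}

\begin{remark}\label{rem:necessary}
The estimate fails for non-invertible polynomial maps of the plane: the $n$-th iterate of $(x,y)\mapsto(x+x^2,y^2)$ has $4^n$ fixed points with multiplicity but only $4^n-2^n$ distinct ones. It also fails in characteristic $p$. There the additive H\'enon map $(x,y)\mapsto(y,y^p+2y-x)$ has a constant unipotent differential. The fixed points of its $n$-th iterate form a non-reduced group scheme of order $p^n$, so $N_n\leq p^{n-1}$.
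\end{remark}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:dichotomy}}\label{sec:proof}

Until the end of the proof of Proposition~\ref{prop:mult}, $f$ is a H\'enon map over a number field $K\subset\C$ containing $\sqrt{-1}$. Let $v_0$ be the complex place given by this inclusion. Conjugates are taken over $K$. Implied constants may depend on $f$ and $K$.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] For $M\in\N$, the map $(y_M,x_{-M}):\bA^2\to\bA^2$ is finite of degree $d^{2M}$.
\item[(ii)] There are numbers $R_v\geq1$, equal to $1$ for almost all $v$ and at least $2$ for archimedean $v$, such that the following hold for $z\in\bar K_v^2$.
\begin{itemize}
\item[(a)] If $z$ is periodic then $|z|_v\leq R_v$.
\item[(b)] If $|y_M(z)|_v,|x_{-M}(z)|_v\leq R_v$ then $|f^j(z)|_v\leq R_v$ for $|j|\leq M$.
\item[(c)] If $v$ is archimedean, $n\in\N$, and $|f^n(z)-z|_v\leq1$, then $|f^j(z)|_v\leq R_v$ for $0\leq j\leq n$.
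\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
Over the polynomial ring in $t_{-sM}$ and $t_{sM+1}$, the algebra $K[x,y]$ is presented by the variables $t_i$ and the relations \eqref{eq:rec} for $-sM<i\leq sM$. The leading monomials $t_i^{d_i}$ are pairwise coprime, so the relations form a Gr\"obner basis. Hence the algebra is free on the monomials $\prod t_i^{e_i}$ with $0\leq e_i<d_i$. This gives (i).

For finite $v$, choose $R_v$ so that $|p_i(t)|_v>|t'+a_it''|_v$ for all $i$ whenever $|t|_v>R_v$ and $|t'|_v,|t''|_v\leq|t|_v$. The value $1$ works for almost all $v$. For archimedean $v$, require the same inequality whenever $|t|_v>R_v-1$ and $|t'|_v,|t''|_v\leq|t|_v+1$. Each assertion in (ii) follows by applying \eqref{eq:rec} at an index maximizing $|t_i(z)|_v$. The maximum is taken over $i\in\Z$ in (a), over $-sM\leq i\leq sM+1$ in (b), and over $1\leq i\leq sn$ in (c).
\end{proof}

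\begin{lemma}\label{lem:degree}
For every irreducible curve $Y$ there is $j_0\in\Z$ such that $\deg f^j(Y)\geq d^{|j-j_0|}/(d+1)$ for all $j\in\Z$. In particular no curve is periodic.
\end{lemma}

\begin{proof}
Let $\delta^\pm(Y)$ be the mass of $dd^cG^\pm$ on the normalization of $Y$. Comparing growth at infinity by means of (G1), we get
$$\max\{\delta^+(Y),\delta^-(Y)\}\leq\deg Y\leq\delta^+(Y)+\delta^-(Y),\qquad\delta^\pm(f^j(Y))=d^{\pm j}\delta^\pm(Y).$$
Every $f^j(Y)$ has degree at least $1$, so both masses are positive. Choose $j_0$ so that the ratio of the two masses of $f^{j_0}(Y)$ lies in $[1/d,d]$. Both are then at least $1/(d+1)$, and the bound follows.
\end{proof}

All our auxiliary polynomials come from the next result.

\begin{proposition}[Yuan]\label{prop:yuan}
Let $\cX$ be an integral projective flat $\cO_K$-scheme of dimension $3$. Let $\bar L_1,\bar L_2$ be nef Hermitian line bundles on $\cX$ with $\bar L_1^3>3\bar L_1^2\bar L_2$. Then some positive multiple of $\bar L_1-\bar L_2$ has a non-zero global section of supremum norm at most $1$.
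\end{proposition}

\begin{proof}
For ample bundles this is \cite[Theorem~2.2]{Yua08} combined with Minkowski's theorem. In general, apply that case to $k\bar L_1+\bar L_3$ and $k\bar L_2+\bar L_3$, with $\bar L_3$ ample and $k$ large.
\end{proof}

Fix a smooth radial subharmonic function $\chi$ on $\C$ such that $\chi(t)\geq\log^+|t|$, with equality for $|t|\geq2$. By Lemma~\ref{lem:basic}(i),
$$\nu_M:=d^{-2M}\,dd^c\chi(y_M)\wedge dd^c\chi(x_{-M})$$
is a probability measure on $\C^2$. Let $\Sigma_M\subset\Qbar^2$ be the Zariski dense set on which $y_M$ and $x_{-M}$ are roots of unity.

\begin{proposition}\label{prop:aux}
Let $\Phi:\bP^r(\C)\to[0,1]$ be smooth. There is $C_0\in\N$ with the following property. Let $A,D,M,T\in\N$ satisfy $C_0A^2DT\leq d^M$. Let $\Psi=(1,\Psi_1,\ldots,\Psi_r)$ consist of polynomials in $K[x,y]$ of degree at most $D$, and assume that $h(\Psi(z))\leq T$ on $\Sigma_M$. Put $\phi=\Phi\circ\Psi$. Then there are $m\in\N$ and a non-zero $P\in K[x,y]$ of degree at most $2md^M$ such that, for all $v$ and all $z\in\bar K_v^2$,
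\begin{equation}\label{eq:aux}
\frac1m\log|P(z)|_v\leq\log^+|y_M(z)|_v+\log^+|x_{-M}(z)|_v+\kappa_v(z).
\end{equation}
Here $\kappa_v=0$ for finite $v$, $\kappa_v=3$ for archimedean $v\neq v_0$, and
$$\kappa_{v_0}(z)=3+A\left(\int\phi\,d\nu_M-\phi(z)\right).$$
\end{proposition}

\begin{proof}
In this proof, implied constants may also depend on $\Phi$. Choose $q\in\N$ such that $q\omega_{FS}-dd^c\Phi\geq0$, where $\omega_{FS}$ is the Fubini-Study form. Let $\cX$ be the closure of the image of
$$(\id,y_M,x_{-M},\Psi):\ \bA^2_K\longrightarrow(\bP^2\times\bP^1\times\bP^1\times\bP^r)_{\cO_K}.$$
Let $L$ and $H$ be the pullbacks to $\cX$ of $\cO_{\bP^1\times\bP^1}(1,1)$ and $\cO_{\bP^r}(q)$. Each is trivialized on $\bA^2_K$ by a section $1$, and we describe metrics by their weights $-\log\|1\|$.

At every archimedean place, give $\bar L$ the weight $\chi(y_M)+\chi(x_{-M})+1$ and give $\bar H$ the weight $q\log\|\Psi\|+1$. Let $\bar H'$ be obtained from $\bar H$ by adding $\int\phi\,d\nu_M-\phi$ to the weight at $v_0$. Let $\bar\cO(c)$ be the trivial bundle with weight $c$ at every archimedean place. The bundles $\bar L-\bar\cO(1)$, $\bar H$, $\bar H'$, and $\bar\cO(c)$ for $c\geq0$ have semipositive curvature and are generated by sections of norm at most $1$. They are therefore nef, and all their intersection numbers are non-negative.

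We divide arithmetic intersection numbers by $[K:\Q]$. Since $c_1(\bar L)^2=2d^{2M}\nu_M$ at $v_0$, we have
\begin{equation}\label{eq:main terms}
\bar L^3\geq3L_K^2=6d^{2M}\qquad\text{and}\qquad\bar L^2\bar H'=\bar L^2\bar H.
\end{equation}

To bound the other intersection numbers, put $B=\lfloor d^M/D\rfloor$ and $\bar L_0=\bar L+B(\bar H+\bar H')$. On the generic fiber, $L_0$ is generated by sections given by polynomials of degree $O(d^M)$. So $L_{0,K}^2\ll d^{2M}$ by B\'ezout's theorem. The height attached to $\bar L_0$ is less than some $c\ll BT$ on $\Sigma_M$. If we had $\bar L_0^3>3cL_{0,K}^2$, then Proposition~\ref{prop:yuan} for $\bar L_0$ and $\bar\cO(c)$ would show that this height is at least $c$ outside a curve. This is impossible because $\Sigma_M$ is Zariski dense. Hence $\bar L_0^3\ll BTd^{2M}$. Expanding the cube gives
\begin{equation}\label{eq:error terms}
\bar L\bar H\bar H'\ll Td^{2M}/B\qquad\text{and}\qquad\bar H\bar H'^2\ll Td^{2M}/B^2.
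\end{equation}

Now take $\bar L_1=\bar L+A\bar H'$ and $\bar L_2=A\bar H$. Since $B\geq C_0A^2T$, the relations \eqref{eq:main terms} and \eqref{eq:error terms} yield
$$\bar L_1^3-3\bar L_1^2\bar L_2\geq\bar L^3-6A^2\bar L\bar H\bar H'-3A^3\bar H\bar H'^2\geq\left(6-O(1/C_0)\right)d^{2M}.$$
This is positive when $C_0$ is large. Proposition~\ref{prop:yuan} then gives a non-zero section of some $m(\bar L_1-\bar L_2)$ of norm at most $1$, and the underlying bundle is $mL$. On $\bA^2_K$ the section is a polynomial $P$. Its integrality is \eqref{eq:aux} at the finite places. The norm bound gives \eqref{eq:aux} at the archimedean places, since $\chi(t)\leq\log^+|t|+\log2$. Finally, \eqref{eq:aux} at $v_0$ forces $\deg P\leq2md^M$.
\end{proof}

We now introduce the compact set
$$\cB=\left\{z\in\cK:\ \text{some unit vector $\xi$ has $\|Df^j(z)\xi\|\leq1$ for all $j\in\Z$}\right\}.$$
Periodic points are algebraic. For a periodic point $z$, let $\beta(z)\in[0,1]$ be the proportion of its conjugates that lie in $\cB$.

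\begin{proposition}\label{prop:generic}
Put $\theta=d^{-1/4}$. There are $C_1>1$ and curves $Y_1\subseteq Y_2\subseteq\cdots$ such that $\deg Y_k\leq C_1^k$ and $\beta(z)\leq C_1\theta^k$ for every periodic point $z\notin Y_k$.
\end{proposition}

\begin{proof}
It suffices to treat large $k$, and the inclusions can be arranged afterwards by taking unions. Put
$$N=\ell k,\qquad M=N+k,\qquad A=\lfloor d^{k/3}\rfloor,$$
where $\ell\in\N$ is a constant chosen below.

\textbf{Step 1:} the test function. Let $U=Df^N$ and $V=Df^{-N}$. Let $\Delta$ be the vector of the four determinants formed by a row of $U$ and a row of $V$. Put
$$\Psi=(1,U,V,\Delta)\qquad\text{and}\qquad\phi=\frac{1+\|U\|^2+\|V\|^2}{1+\|U\|^2+\|V\|^2+\|\Delta\|^2}.$$
Then $\phi=\Phi\circ\Psi$ for a smooth function $\Phi$ on $\bP^{12}(\C)$ that does not depend on $k$.

Write $R=R_{v_0}$. On the support of $\nu_M$ we have $|f^j(z)|_{v_0}\leq R$ for $|j|\leq M$, by Lemma~\ref{lem:basic}. By the chain rule, $dy_M$ and $dx_{-M}$ are there linear combinations of the rows of $U$ and of $V$ respectively, with coefficients bounded by $e^{O(k)}$. So the density of $\nu_M$ is at most $C^kd^{-2M}\|\Delta\|^2$, with $C$ independent of $\ell$ and $k$. Hence
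$$\int\phi\,d\nu_M\leq C^kd^{-2M}\int_{\operatorname{supp}\nu_M}\left(1+\|U\|^2+\|V\|^2\right)d\vol.$$
If $Q$ is a polynomial of degree at most $d^N$, the area formula on each line $y=\text{const}$ gives
$$\int_{|x|,|y|,|Q|\leq R}|\partial_xQ|^2\,d\vol\leq\pi^2R^4d^N,$$
and likewise for $\partial_yQ$. Applying this to the coordinates of $f^{\pm N}$, we get $\int\phi\,d\nu_M\ll C^kd^{-N}$. We fix $\ell$ so large that $A\int\phi\,d\nu_M\leq1$.

The entries of $\Psi$ have degree at most $2d^N$. Lemma~\ref{lem:basic}(ii)(b) and the chain rule give $h(\Psi(z))\ll N$ on $\Sigma_M$. Since $A^2Nd^N=o(d^M)$, Proposition~\ref{prop:aux} applies for large $k$. Let $m$ and $P$ be as given there.

\textbf{Step 2:} we show that $\beta(z)\ll M/A$ if $z$ is periodic and $P$ vanishes at $z$ to order at most $2m$.

Put $R_v'=R_v$ for finite $v$ and $R'_v=R_v+1$ otherwise. Choose Lipschitz constants $\Lambda_v\geq1$ for $f^{\pm1}$ on $\{|\cdot|_v\leq R_v'\}$, with $\Lambda_v=1$ for almost all $v$. Let $z'\in\bar K_v^2$ be periodic. On the bidisk of radius $\Lambda_v^{-M}$ around $z'$, induction gives $|f^j-f^j(z')|_v\leq\Lambda_v^{|j|-M}$ and $|f^j|_v\leq R_v'$ for $|j|\leq M$. By \eqref{eq:aux} we have on this bidisk
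$$\log|P|_v\leq c_vm,$$
where $c_v$ does not depend on $k$ and is zero for almost all $v$.

At $v_0$, the second derivatives of $f^{\pm N}$ on the bidisk are bounded by $e^{O(N)}$. After enlarging $\Lambda_{v_0}$ independently of $k$, we may therefore assume that $\|U-U(z')\|\leq1$ and $\|V-V(z')\|\leq1$ there. Suppose that $z'\in\cB$, and let $\xi$ be a corresponding unit vector. Then $\|U\xi\|,\|V\xi\|\leq2$ on the bidisk. Computing in an orthonormal basis containing $\xi$, we see that each entry of $\Delta$ has modulus at most $2(\|U\|+\|V\|)$. Thus $\phi\geq1/33$ on the bidisk, and the bound improves to
$$\log|P|_{v_0}\leq c_{v_0}m-mA/33.$$

Let $b\in K(z)^*$ be a non-zero Taylor coefficient of $P$ at $z$ of order at most $2m$. For every $K$-embedding $\iota:K(z)\to\bar K_v$, Cauchy's inequality at $\iota(z)$ gives
$$\log|\iota(b)|_v\leq c_vm+2mM\log\Lambda_v.$$
When $v=v_0$ and $\iota(z)\in\cB$, we may subtract $mA/33$ from the right side. The product formula for $b$ now gives $A\beta(z)\ll M$. In particular $\beta(z)\ll\theta^k$.

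\textbf{Step 3:} the zero estimate. Let $Z$ be the set of points at which $P$ vanishes to order greater than $2m$. Let $Q$ be the greatest common divisor of all partial derivatives of $P$ of orders $0,\ldots,m$. Each irreducible factor of $Q$ divides $P$ more than $m$ times, so the curve $\{Q=0\}$ has degree at most $2d^M$.

Let $F_1,F_2$ be general linear combinations of these derivatives. Then $F_1/Q$ and $F_2/Q$ are coprime, have degree at most $2md^M$, and vanish to order at least $m$ on $Z\setminus\{Q=0\}$. By B\'ezout's theorem this set has at most $4d^{2M}$ points. Adding a line through each of them, we obtain a curve of degree at most $6d^{2M}=6d^{2(\ell+1)k}$ containing $Z$. By Step 2, this curve has the required property.
\end{proof}

The next proposition deals with a fixed curve. We use two known results on an irreducible curve $Y$ that contains infinitely many periodic points.
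\begin{itemize}
\item[(C1)] (Gauthier-Zhang \cite{GZ26}.) There are $r\in\N$ and a polynomial involution $\sigma$ of $\C^2$ with fixed locus $Y$ such that $\sigma\circ f^r\circ\sigma=f^{-r}$.
\item[(C2)] (Dujardin-Favre \cite[\S2]{DF17}, using the equidistribution theorem of Autissier and Thuillier.) If $Y$ is defined over $K$, then along any sequence of distinct periodic points of $Y$, the uniform probability measures on the conjugates converge weakly to a multiple of $dd^cG^+|_Y$.
\end{itemize}

\begin{proposition}\label{prop:curve}
Let $Y$ be a curve and let $\eta>0$. Only finitely many periodic points $z\in Y$ satisfy $\beta(z)\geq\eta$.
\end{proposition}

\begin{proof}
Suppose otherwise. We may take $Y$ irreducible, and it is then defined over $\Qbar$. After replacing $K$ by a finite Galois extension, and $Y$ and the points by suitable conjugates, we may assume that $Y$ is defined over $K$. Since $\cB$ is closed, (C2) shows that $dd^cG^+|_Y$ gives positive mass to $\cB$. We will prove that this mass is zero.

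\textbf{Step 1:} two vector fields. Let $\sigma$ and $r$ be as in (C1). Polynomial automorphisms of $\C^2$ of finite order are linearizable \cite{Kam79}, so $\sigma$ is conjugate to $(x,y)\mapsto(x,-y)$. Hence there are a polynomial isomorphism $\gamma:\C\to Y$ and polynomial vector fields $\xi_1=\gamma'$ and $\xi_2$ along $\gamma$ such that
$$D\sigma\,\xi_1=\xi_1,\qquad D\sigma\,\xi_2=-\xi_2,\qquad\det(\xi_1,\xi_2)\in\C^*.$$
Write $Df^n(\gamma(\tau))\xi_i(\tau)=(u_{i,n}(\tau),w_{i,n}(\tau))$. These are polynomials in $\tau$.

Put $e_j=\max\{0,\deg t_j\circ\gamma\}$. Two consecutive $e_j$ cannot both vanish, because $(t_j,t_{j+1})$ is an automorphism. The sequence $(e_j)$ cannot decrease strictly forever, and \eqref{eq:rec} shows that $e_j\geq e_{j-1}$ implies $e_{j+1}=d_je_j$. So $e_{j+1}=d_je_j>0$ for all large $j$. Hence there is $\delta>0$ such that, for large $n$,
\begin{equation}\label{eq:degrees}
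\deg x_n\circ\gamma<\deg y_n\circ\gamma=\delta d^n\qquad\text{and}\qquad\deg w_{i,n}\leq\delta d^n+O(1).
\end{equation}
The last bound follows by induction from $dt_{j+1}=p_j'(t_j)\,dt_j-a_j\,dt_{j-1}$.

Put $G=G^+\circ\gamma$ and $\Omega=\{G>0\}$. By (G2) and \eqref{eq:degrees}, $G(\tau)=\delta\log|\tau|+O(1)$ at infinity. By the maximum principle $\Omega$ has no bounded component. Thus $\Omega\cup\{\infty\}$ is a domain with Green function $G/\delta$, and it is regular because $G$ is continuous. Let $\omega_\tau$ be its harmonic measure seen from $\tau$, so that $dd^cG=\delta\omega_\infty$.

Let $\gamma(\tau)\in\cB$, with corresponding unit vector $\xi$. We have $Df^{rn}D\sigma\,\xi=D\sigma\,Df^{-rn}\xi$, and $D\sigma$ is bounded on $\cK$. So the images of $\xi\pm D\sigma\,\xi$ under $Df^{rn}$ are uniformly bounded. These two vectors are multiples of $\xi_1(\tau)$ and $\xi_2(\tau)$ respectively, and one of them has norm at least $1$. It follows that, for some constant $C\geq1$, the set $\gamma^{-1}(\cB)$ is covered by the two compact sets
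$$\cE_i=\{\tau\in\C\setminus\Omega:\ |w_{i,rn}(\tau)|\leq C\ \text{for all }n\in\N\}\qquad(i=1,2).$$
It remains to show that $\omega_\infty(\cE_i)=0$.

\textbf{Step 2:} the holomorphic functions $\psi_i=2\partial G^+(\xi_i)$ on $\Omega$ are not identically zero. For $i=1$ this is clear, since $\psi_1=2\partial_\tau G\sim\delta/\tau$ at infinity.

By (G2), we have $2\partial_yG^+=(1+o(1))/y$ as $(x/y,1/y)\to(0,0)$. Fix a large $n$, and evaluate $2\partial G^+\wedge dx$ at $f^n(\gamma(\tau))$ on the pair $(Df^n\xi_1,Df^n\xi_2)$. The determinant of this pair is a non-zero constant. Using $G^+\circ f^n=d^nG^+$, we obtain
$$d^n(\psi_1u_{2,n}-\psi_2u_{1,n})=\frac{c+o(1)}{y_n(\gamma(\tau))}\qquad(\tau\to\infty)$$
with $c\neq0$. If $\psi_2$ vanished identically, then $u_{2,n}$ would be a non-zero polynomial tending to $0$ at infinity, which is absurd.

\textbf{Step 3:} subharmonicity. By (G1), the forward orbits of the points of $\gamma(\partial\Omega)$ stay in a compact set. So $|w_{i,n}|\leq e^{C'n}$ on $\partial\Omega$ for all $n\in\N$, with some $C'>\log d$. When $w_{i,n}\neq0$, the function $\log|w_{i,n}|-(\deg w_{i,n})G/\delta$ is subharmonic on $\Omega\cup\{\infty\}$. For fixed $\tau\in\Omega$ and $n\to\infty$ through multiples of $r$, this and \eqref{eq:degrees} give
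$$\log|w_{i,n}(\tau)|\leq d^nG(\tau)+C'n\left(1-\omega_\tau(\cE_i)\right)+O(1).$$
On the other hand, (G2) gives $w_{i,n}/(d^n\,y_n\circ\gamma)\to\psi_i$ and $\log|y_n(\gamma(\tau))|=d^nG(\tau)+O(1)$. If $\psi_i(\tau)\neq0$, we deduce that
$$\log|w_{i,n}(\tau)|=d^nG(\tau)+n\log d+O(1).$$
Therefore $\omega_\tau(\cE_i)\leq\kappa:=1-(\log d)/C'$. By Step 2 and continuity, this holds for all $\tau\in\Omega\cup\{\infty\}$.

The harmonic function $\tau\mapsto\omega_\tau(\cE_i)$ is thus at most $\kappa$, and it tends to $0$ at every point of $\partial\Omega\setminus\cE_i$. By the maximum principle it is at most $\kappa\int g\,d\omega_\tau$ for every continuous function $g$ on $\partial\Omega$ that majorizes the indicator function of $\cE_i$. Hence $\omega_\tau(\cE_i)\leq\kappa\,\omega_\tau(\cE_i)$. Since $\kappa<1$, we get $\omega_\infty(\cE_i)=0$.
\end{proof}

\begin{proposition}\label{prop:count}
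Let $\eta>0$. Let $\cS_n$ be the set of fixed points $z$ of $f^n$ such that $Df^n$ has an eigenvalue of modulus $1$ at a proportion at least $\eta$ of the conjugates of $z$. Then $|\cS_n|\leq e^{o(n)}$.
\end{proposition}

\begin{proof}
Fix $\epsilon\in(0,1)$, let $n$ be large, and put $w=\lceil\epsilon n\rceil$. Let $Y_k$ be the curves in Proposition~\ref{prop:generic}. Let $\cZ$ be the union of the sets $Y'\cap f^{-j}(Y'')$, where $0\leq j\leq w$ and $Y',Y''$ are irreducible components of $Y_w$ with $Y''\neq f^j(Y')$. By B\'ezout's theorem,
$$|\cZ|\leq(w+1)d^wC_1^{2w}.$$
At most $n|\cZ|$ fixed points of $f^n$ have an orbit meeting $\cZ$. Since $\epsilon$ is arbitrary, it suffices to show that the other points of $\cS_n$ lie in a finite set independent of $n$. Let $z$ be such a point and put $z_j=f^j(z)$.

Suppose that $z'$ is a conjugate of $z$ and that $\xi$ is an eigenvector of $Df^n(z')$ whose eigenvalue has modulus $1$. The function $j\mapsto\|Df^j(z')\xi\|$ has period $n$. At an index $j$ where it is largest, we have $f^j(z')\in\cB$. Averaging over the conjugates gives
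\begin{equation}\label{eq:must visit}
\sum_{j=0}^{n-1}\beta(z_j)\geq\eta.
\end{equation}

Let $k_j\in\N\cup\{\infty\}$ be the least $k$ with $z_j\in Y_k$. Then $\beta(z_j)\leq C_1\theta^{k_j-1}$. We claim that there is a constant $C_2$ such that
\begin{equation}\label{eq:few visits}
|\{0\leq j<n:\ k_j\leq k\}|\leq C_2k/\epsilon\qquad\text{for }1\leq k\leq w.
\end{equation}
Split $\{0,\ldots,n-1\}$ into at most $2/\epsilon$ intervals of at most $w$ integers each. In a given interval, let $i$ be the first index with $k_i\leq k$, and let $Y'$ be a component of $Y_k$ through $z_i$. Let $j$ be another such index in the interval, and let $Y''$ be a component of $Y_k$ through $z_j$. Since $z_i\notin\cZ$, we must have $Y''=f^{j-i}(Y')$. Hence $\deg f^{j-i}(Y')\leq C_1^k$. By Lemma~\ref{lem:degree} there are only $O(k)$ such $j$. This proves \eqref{eq:few visits}.

Choose $k_*$, depending on $\epsilon$ and $\eta$ but not on $n$, so that
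$$\sum_{k>k_*}(C_2k/\epsilon)\,C_1\theta^{k-1}\leq\eta/4.$$
For large $n$ we have $w\geq k_*$ and $nC_1\theta^w\leq\eta/4$. The indices with $k_*<k_j\leq w$ and those with $k_j>w$ then contribute at most $\eta/2$ in total to \eqref{eq:must visit}. By \eqref{eq:few visits}, some $z_j\in Y_{k_*}$ satisfies $\beta(z_j)\geq\eta\epsilon/(2C_2k_*)$. By Proposition~\ref{prop:curve} there are only finitely many periodic points with this property. So $z$ belongs to one of finitely many cycles that do not depend on $n$.
\end{proof}

We turn to multiplicities. Put $R=R_{v_0}$ and $W=\{z\in\C^2:|z|_{v_0}\leq R\}$. We need the following form of Yomdin's theorem.
\begin{itemize}
\item[(Y)] For every $\epsilon>0$ there are $\rho>0$ and $C>0$ with the following property. Let $n\in\N$, and let $S$ be a Borel set such that $f^j(S)$ lies in $W$ and has diameter at most $\rho$ for $0\leq j\leq n$. Then the graph of $f^n$ over $S$ has four-dimensional volume at most $Ce^{\epsilon n}$.
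\end{itemize}
Indeed, consider a $C^\infty$ self-map of a compact manifold and a smooth cube in that manifold. By \cite[Theorem~1.8]{Yom87} (see also \cite{Gro87}), the part of the cube lying in a Bowen ball of length $n$ and sufficiently small radius has $n$-th image of volume $O(e^{\epsilon n})$, uniformly in the center of the ball. Apply this to a smooth self-map of a large torus that agrees with $\id\times f$ near $W\times W$, and to a cube in the diagonal.

\begin{proposition}\label{prop:mult}
For every $\epsilon>0$ there is $C>0$ such that $\mult_n(z)\leq Ce^{4\epsilon n}$ for all $n\in\N$ and all fixed points $z$ of $f^n$.
\end{proposition}

\begin{proof}
For a periodic point $z$ and a function $g$, let $\langle g\rangle_z$ be the mean of $g$ over the conjugates of $z$. Let $W_M$ be the set of points whose iterates of index $|j|\leq M$ all lie in $W$. It contains every periodic point.

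\textbf{Step 1:} for every $\eta>0$, we construct $M\in\N$, a curve $Y$ over $K$, and a plurisubharmonic function $\varphi$ on $\C^2$ with $e^\varphi$ continuous, such that
\begin{equation}\label{eq:peak}
\varphi\leq-\|\cdot\|^2\ \text{ on }W_M,\qquad\left\langle\varphi+\|\cdot\|^2\right\rangle_z\geq-\eta\ \text{ for all periodic }z\notin Y.
\end{equation}
Choose a smooth function $\Phi:\bP^2(\C)\to[0,1]$ equal to $\|z\|^2/(4R^2)$ on $W$, and take $\Psi=(1,x,y)$. The height of $\Psi$ on $\Sigma_M$ is bounded independently of $M$. Given $A\in\N$, we may therefore apply Proposition~\ref{prop:aux} to $\Phi$ and to $1-\Phi$ with the same large $M$. Call the resulting pairs $(m_+,P_+)$ and $(m_-,P_-)$, and put
$$\varphi_\pm=\frac{\log|P_\pm|}{m_\pm A},\qquad\kappa=\int\Phi\,d\nu_M,\qquad Y=\{P_+P_-=0\}.$$
There is a constant $c$, independent of $A$ and $M$, such that
$$\varphi_\pm\leq\pm(\kappa-\Phi)+c/A\ \text{ on }W_M,\qquad\langle\varphi_\pm\rangle_z\geq-c/A\ \text{ for periodic }z\notin Y.$$
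The first inequality is \eqref{eq:aux} at $v_0$. The second follows from \eqref{eq:aux} at the other places, Lemma~\ref{lem:basic}(ii)(a), and the product formula for $P_\pm(z)$. The two inequalities for $\varphi_-$ give $\langle\Phi\rangle_z\geq\kappa-2c/A$. It follows that $\varphi=4R^2(\varphi_+-\kappa-c/A)$ satisfies \eqref{eq:peak} once $A\geq16R^2c/\eta$.

\textbf{Step 2:} the choice of a conjugate. Let $\rho$ be given by (Y). Partition $W$ into $q$ Borel cells of diameter at most $\rho$, and choose $\lambda>0$ with $qe^{-\lambda\rho^2/4}\leq\epsilon$. Apply Step 1 with $\eta=\epsilon/\lambda$. Let $b$ be the number of irreducible components of $Y$, and choose $\ell\in\N$ with $b\log(q+1)\leq\epsilon\ell$. From now on, implied constants may depend on these choices, but not on $n$ or $z$.

By Lemma~\ref{lem:degree}, the set $Y'\cap f^{-j}(Y')$ is finite for each component $Y'$ of $Y$ and each $1\leq j\leq\ell$. Only finitely many cycles meet these sets, and their multiplicities are bounded by Remark~\ref{rem:SS}. Let $z$ be a fixed point of $f^n$ on any other cycle. Put $z_j=f^j(z)$ and
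$$J=\{j:\ M\leq j\leq n-M,\ z_j\notin Y\}.$$
Successive visits of the orbit to a given component of $Y$ are more than $\ell$ steps apart. So $n+1-|J|\leq2M+b(1+n/\ell)$, and
\begin{equation}\label{eq:bad times}
(q+1)^{n+1-|J|}\ll e^{\epsilon n}.
\end{equation}
Neither $J$ nor $\mult_n(z)$ changes when $z$ is replaced by a conjugate. By \eqref{eq:peak} we may thus assume that
$$\sum_{j\in J}\left(\varphi(z_j)+\|z_j\|^2\right)\geq-\eta n.$$

\textbf{Step 3:} the mean value inequality. Let $(\cdot\,|\,\cdot)$ be the Hermitian product on $\C^2$, and define
$$u(z')=\exp\Bigg(\lambda\sum_{j\in J}\Big(\varphi(f^j(z'))+2\operatorname{Re}\,(f^j(z')\,|\,z_j)-\|z_j\|^2\Big)\Bigg).$$
This function is non-negative, continuous, and plurisubharmonic. By Step 2, $u(z)\geq e^{-\epsilon n}$.

Put $F=f^n-\id$ and $\cU=\{\|F\|<1\}$. By Lemma~\ref{lem:basic}(ii)(c), $f^j(\cU)\subseteq W$ for $0\leq j\leq n$. So $F$ maps $\cU$ properly onto the unit ball, and $f^j(\cU)\subseteq W_M$ for $j\in J$. By \eqref{eq:peak},
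\begin{equation}\label{eq:gaussian}
u(z')\leq\prod_{j\in J}\exp\left(-\lambda\|f^j(z')-z_j\|^2\right)\qquad\text{for }z'\in\cU.
\end{equation}
Summing $u$ over the fibers of $F$, with multiplicities, gives a plurisubharmonic function on the ball. The mean value inequality at the center yields
\begin{equation}\label{eq:mean value}
\mult_n(z)\,u(z)\ll\int_{\cU}u\,|\det DF|^2\,d\vol.
\end{equation}

For each $0\leq j\leq n$, divide $W$ into $q+1$ pieces. The central piece consists of the points within distance $\rho/2$ of $z_j$. The other pieces are the $q$ cells with the central piece removed. Partition $\cU$ according to the pieces visited at the times $0,\ldots,n$.

Each part $S$ of this partition satisfies the hypothesis of (Y). Since $F$ is the composition of $(\id,f^n)$ with a fixed linear map, we get $\int_S|\det DF|^2d\vol\ll e^{\epsilon n}$. By \eqref{eq:gaussian}, we have $u\leq e^{-i\lambda\rho^2/4}$ on $S$, where $i$ is the number of times $j\in J$ at which $S$ visits a non-central piece. Summing over all the parts and using \eqref{eq:bad times}, we find
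$$\int_{\cU}u\,|\det DF|^2\,d\vol\ll e^{\epsilon n}\left(1+qe^{-\lambda\rho^2/4}\right)^{|J|}(q+1)^{n+1-|J|}\ll e^{3\epsilon n}.$$
Together with \eqref{eq:mean value} and $u(z)\geq e^{-\epsilon n}$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $f$ is defined over $\Qbar$. Every conjugate of a parabolic point is parabolic, so (i) follows from Proposition~\ref{prop:count} with $\eta=1$. Part (ii) follows from Proposition~\ref{prop:mult}.

In general, consider the $\Q$-algebra generated by the $a_i^{\pm1}$, the coefficients of the $p_i$, and the inverses of their leading coefficients. Let $\cR$ be its integral closure in $\C$. There is a ring homomorphism $\iota:\cR\to\Qbar$. It sends $f$ to a H\'enon map $\tilde f$ of the same degree.

The fixed point scheme of $f^n$ over $\cR$ is defined by the equations \eqref{eq:rec} with indices taken modulo $sn$. As in Lemma~\ref{lem:basic}(i), its algebra is free of rank $d^n$. In particular the complex fixed points of $f^n$ have coordinates in $\cR$. Choose a linear form $g$ over $\Q$ that separates the fixed points of $\tilde f^n$. The characteristic polynomial of multiplication by $g$ on this algebra is $\prod_z(X-g(z))^{\mult_n(z)}$, and its formation commutes with $\iota$. Hence, for every fixed point $\tilde z$ of $\tilde f^n$,
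$$\mult_n(\tilde z)=\sum_{\iota(z)=\tilde z}\mult_n(z).$$
So (ii) for $\tilde f$ implies (ii) for $f$, and it shows that the map $z\mapsto\iota(z)$ on fixed points of $f^n$ has fibers of size at most $e^{o(n)}$. This map sends parabolic points to parabolic points, because it preserves the equations $\det(Df^{kn}(z)-I)=0$. Thus (i) for $f$ follows from (i) for $\tilde f$.

Finally, (i) and (ii) give $0\leq E_n(f)\leq e^{2\epsilon n}$ for large $n$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
By \cite{FM89}, either the iterates of $f$ have bounded degree or $f$ is conjugate to a H\'enon map. In the first case the finite numbers $N_n(f)$ are bounded, by B\'ezout's theorem. Taking $n=k!$ shows that $f$ has finitely many cycles, so $\zeta_f$ is rational.

Now let $f$ be a H\'enon map, and write $E_n=E_n(f)$. By Theorem~\ref{thm:main}, the series
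$$Z(X):=(1-dX)\,\zeta_f(X)=\exp\left(-\sum_{n=1}^{\infty}\frac{E_n}{n}X^n\right)\in1+X\Z[[X]]$$
is holomorphic and has no zeros in the unit disk. By the P\'olya-Carlson theorem, it is rational or has the unit circle as a natural boundary. The same then holds for $\zeta_f$.

If $Z$ is rational, then $E_n$ is a fixed finite sum of terms $\pm\alpha^n$ with $|\alpha|\leq1$, so it is bounded. Any finitely many parabolic cycles each contribute at least $1$ to $E_n$ when $n$ is sufficiently divisible. Hence there are only finitely many parabolic cycles.

Conversely, suppose that there are only finitely many parabolic cycles. Then $E_n$ is bounded by Remark~\ref{rem:SS}. Write $Z=\prod_{m\geq1}(1-X^m)^{b_m}$ with $b_m\in\Z$, so that $E_n=\sum_{m\mid n}mb_m$. By M\"obius inversion, $|mb_m|$ is at most a constant times the number of divisors of $m$. Therefore $b_m=0$ for large $m$, and $Z$ is rational.
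\end{proof}

\section{Further applications}\label{sec:further}

The first application says that a H\'enon map has as many cycles as the full shift on $d$ symbols, up to a subexponential error. Thus every secondary term $d^m$, with $n/m$ fixed, is visible in the count. Let $\mu$ be the M\"obius function.

\begin{corollary}\label{cor:orbits}
Let $f$ be a complex H\'enon map of degree $d$. For every $\epsilon>0$, the number of cycles of $f$ of exact length $n$ is
$$\frac1n\sum_{m\mid n}\mu(n/m)\,d^m+O(e^{\epsilon n}).$$
\end{corollary}

\begin{proof}
This number equals $\frac1n\sum_{m\mid n}\mu(n/m)N_m(f)$. Apply Theorem~\ref{thm:main} to each term.
\end{proof}

The second application carries the dichotomy to a class of automorphisms in every even dimension.

\begin{corollary}\label{cor:products}
Let $g_1,\ldots,g_k$ be complex H\'enon maps, and let $g=g_1\times\cdots\times g_k$ act on $\C^{2k}$. Then either $\zeta_g$ is rational, or there is $D\in\N$ such that $\zeta_g$ is meromorphic in the disk $|X|<1/D$ and has the circle $|X|=1/D$ as a natural boundary.
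\end{corollary}

\begin{proof}
Expand
$$N_n(g)=\prod_{i=1}^k\left((\deg g_i)^n-E_n(g_i)\right)=\sum_Dc_{D,n}D^n.$$
Here $D$ runs over finitely many distinct positive integers, and $c_{D,n}$ is a fixed polynomial with integer coefficients in the $E_n(g_i)$. Then $\zeta_g(X)=\prod_DZ_D(DX)$, where $Z_D(X)=\exp\left(\sum_nc_{D,n}X^n/n\right)$.

The sequence $E_n(g_i)$ is the difference of the fixed point counts of two maps, namely a full shift and $g_i$. Such differences form a ring, by taking disjoint unions and products. Hence $Z_D$ is a quotient of two zeta functions and lies in $\Z[[X]]$. By Theorem~\ref{thm:main}, it is holomorphic and has no zeros in the unit disk.

If every $Z_D$ is rational, so is $\zeta_g$. Otherwise, take the largest $D$ for which $Z_D$ is not rational. By the P\'olya-Carlson theorem, $Z_D(DX)$ has the natural boundary $|X|=1/D$. All the other factors are non-zero meromorphic functions on a larger disk, and the result follows.
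\end{proof}

The last application concerns volume preserving maps. Recall that a periodic point is a saddle if one of its multipliers lies inside the unit circle and the other lies outside.

\begin{corollary}\label{cor:saddles}
Let $f$ be a H\'enon map over a number field $K\subset\C$ with $\sqrt{-1}\in K$ and $|\det Df|=1$, and let $\eta>0$. For all but at most $e^{o(n)}$ fixed points $z$ of $f^n$, the proportion of saddles among the conjugates of $z$ over $K$ exceeds $1-\eta$.
\end{corollary}

\begin{proof}
The product of the two multipliers has modulus $1$. So a periodic point that is not a saddle has both multipliers on the unit circle, and Proposition~\ref{prop:count} applies.
\end{proof}

\end{document}
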